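\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\tO}{\tilde{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Recenter}{\textsc{Recenter}}
\newcommand{\Sparsify}{\textsc{Sparsify}}

\begin{document}

\title{All-Pairs Min-Cuts in Near-Linear Time\\ in All but the Sparsest Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
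We construct a Gomory-Hu tree, and hence min-cuts for all pairs of vertices, in $\tO(m)+n^{1+o(1)}$ time in an undirected graph with $n$ vertices, $m$ edges and polynomially bounded integer weights. This is near-linear whenever $m\ge n^{1+\delta}$ for a constant $\delta>0$. Even for a single pair of vertices, near-linear time was previously known only for $m=\tilde\Omega(n^{1.5})$. For simple graphs, we also give a deterministic algorithm that runs in $O(m)+n^{1.5+o(1)}$ time. It lists the min-cut values of all pairs in $O(n^2)$ time, which is optimal.
\end{abstract}

\section{Introduction}

The all-pairs min-cuts problem asks, for every two vertices $s,t$ of an undirected graph, for a lightest set of edges that separates $s$ from $t$. Gomory and Hu~\cite{GH61} showed that one weighted tree on the vertex set can store all the answers, and that $n-1$ maxflow computations suffice to build it.

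The recent progress on this problem began with \emph{simple} graphs, that is, unweighted graphs without parallel edges. Abboud, Krauthgamer and Trabelsi~\cite{AKT21a} obtained a running time of $\tO(n^{2.5})$ for them,\footnote{$\tO(\cdot)$ and $\tilde\Omega(\cdot)$ hide factors polylogarithmic in $n$.} and asked whether $\tO(m)$ is possible. Li, Panigrahi and Saranurak~\cite{LPS21}, and independently Abboud {\em et al.}~\cite{AKT21b}, lowered the bound to $n^{2+o(1)}$. Later work reached $\tO(n^2)$ time in weighted graphs~\cite{AKL22}, and then reduced the problem to polylogarithmically many maxflows~\cite{ALPS23,PKYY25}. The best bounds today are $m^{1+o(1)}$, which is attained deterministically~\cite{AKL25}, and $\tO(m+n^{1.5})$, which comes from the maxflow algorithm of~\cite{BLL21}. Thus, when $m\le n^{1.5-\Omega(1)}$, the known algorithms spend superpolylogarithmic time per edge, even on a single pair~\cite{CKL22,BCK24}. In dense graphs, including simple ones, they still lose polylogarithmic factors, and the deterministic ones lose more.

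In this paper, we improve on both bounds. Our main theorem moves the subpolynomial overhead from the edges to the vertices. Throughout, edge weights are positive integers bounded by $\poly(n)$.

\begin{theorem}\label{thm:main}
A Gomory-Hu tree of a weighted graph with $n$ vertices and $m$ edges can be computed with high probability in $\tO(m)+n^{1+o(1)}$ time.
\end{theorem}

This answers the question of~\cite{AKT21a} for all graphs with $m\ge n^{1+\delta}$, for any constant $\delta>0$. It gives no improvement when $m=\tO(n)$. By the known reduction, it is enough to prove the same bound for a single maxflow, and this takes up most of the paper.

\begin{theorem}\label{thm:flow}
A maximum $s$-$t$ flow in a weighted graph with $n$ vertices and $m$ edges can be computed with high probability in $\tO(m)+n^{1+o(1)}$ time.
\end{theorem}

In simple graphs, the setting of~\cite{LPS21}, a separate combinatorial argument removes all overhead on the edges, as well as the randomness.

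\begin{theorem}\label{thm:simple}
A Gomory-Hu tree of a simple graph with $n$ vertices and $m$ edges can be computed deterministically in $O(m)+n^{1.5+o(1)}$ time. In particular, the mincut values of all pairs can be listed in $O(n^2)$ time.
\end{theorem}

The first bound is linear for $m\ge n^{1.5+\delta}$, and the second matches the size of the output.

Our maxflow algorithm draws on two lines of work. From the robust interior point methods of van den Brand {\em et al.}~\cite{BLN20,BLL21}, we take the use of a dynamic expander decomposition, queried on a dyadic schedule, to find the edges whose slack has changed. From the almost-linear time algorithms~\cite{CKL22,BCK24}, we take descent along approximate min-ratio directions. Our descent loop is closest to that of Li~\cite{Li26} and Li and Wice~\cite{LW26}. The min-ratio data structure is the source of the $n^{o(1)}$ overhead, and our contribution is to keep most edges away from it. We follow the central path in $\tO((m/n)^{1/4})$ long steps. After each step we recenter on a graph in which every expander is replaced by a star, and we restore original edges only at vertices that move far. A potential argument shows that only $\tO(\sqrt{mn})$ edges are restored per step.

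The closest work to Theorem~\ref{thm:simple} is that of Kenneth-Mordoch and Krauthgamer~\cite{KK26}. Building on the friendly cut sparsifiers of~\cite{AKT22}, they introduced a \emph{star transform} that preserves all-pairs mincuts of a simple graph with about $n^{1.5}$ edges. We use their transform. What is new is a deterministic way to find the vertex sets to transform in constant time per edge, for which we adapt the well-linked partitioning of~\cite{LPS21}.

We note that near-linear time is known at every density if one settles for $(1+\eps)$-approximate cuts~\cite{LNPS23}, and that it is known for exact cuts in planar graphs~\cite{BSW10}.

\paragraph{Organization.}
Section~\ref{sec:algo} states three lemmas and derives the theorems from them. Sections~\ref{sec:recenter} and~\ref{sec:summary} prove the two lemmas behind the maxflow algorithm. Section~\ref{sec:simple}, which can be read on its own, proves the lemma for simple graphs.

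\section{Gomory-Hu Tree Algorithms}\label{sec:algo}

We assume that the input graph $G=(V,E)$ is connected, that parallel edges have been merged, and that $m\ge n$. For a vertex set $S$, we write $\partial S$ for the set of edges leaving $S$ and $\vol(S)$ for the sum of the degrees in $S$. Every edge has an arbitrary orientation, and $\nabla_e h=h_v-h_{v'}$ for an edge $e=(v,v')$ and a vector $h$ on the vertices. As is usual for interior point methods, we describe the flow algorithm with exact arithmetic at unit cost.

\begin{defn}
A \emph{Gomory-Hu tree} of $G$ is a weighted tree on $V$ with the following property. For all distinct $s,t\in V$, deleting any lightest edge of the $s$-$t$ path splits $V$ into the two sides of an $s$-$t$ mincut of $G$, and the weight of that edge is the value of the cut.
\end{defn}

\paragraph{Reduction to Circulations.}
Theorem~\ref{thm:main} follows from Theorem~\ref{thm:flow} and the next result.

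\begin{theorem}[\cite{ALPS23}; see also {\cite[Table 1]{AKL25}}]\label{thm:reduction}
If a maxflow in an undirected graph with $n$ vertices and $m$ edges takes $T(n,m)\ge m$ time, then a Gomory-Hu tree can be computed with high probability in $n^{1+o(1)}+\tO(T(n,m))$ time.
\end{theorem}

We solve a slightly more general problem than maxflow. Each edge has a weight $w_e$ and an integer \emph{profit} $c_e$ with $|c_e|\le\poly(n)$. The goal is a circulation $f$ with $|f_e|\le w_e$ that maximizes $\sum_e c_ef_e$. To encode an $s$-$t$ maxflow, add a path of two edges from $t$ to $s$, both of weight $\sum_e w_e$. Give profit $1$ to one of them and profit $0$ to every other edge.

\paragraph{Centered Potentials.}
We work with a smoothed dual problem. Let $\psi(z)=|z|-\ln(1+|z|)$, so that $\psi'(z)=z/(1+|z|)$ and $\psi''(z)=(1+|z|)^{-2}$. For potentials $y\in\R^V$ and a parameter $\tau>0$, define
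\[
z_e=\tau w_e(c_e+\nabla_e y),\qquad \Phi_\tau(y)=\sum_e\psi(z_e),\qquad
g_e=\tau w_e\psi'(z_e),\qquad \sigma_e=\frac1{\tau w_e}+|c_e+\nabla_e y|.
\]
We call $\sigma_e$ the \emph{slack} of $e$. As a function of $\nabla_e y$, the term $\psi(z_e)$ has first derivative $g_e$ and second derivative $\sigma_e^{-2}$, and $\sigma_e$ is $1$-Lipschitz.

Let $\omega(t)=\min\{t^2,|t|\}$ and $\bar\omega(t)=\min\{t^2,1\}$. Multiplying $t$ by $C\ge1$ multiplies either function by at most $C^2$. We will often use the inequality
\begin{equation}\label{eq:young}
b\,|t|\le\nu\,\omega(t)+b^2/\nu\qquad\text{for } 0\le b\le\nu .
\end{equation}
To check it, scale to $\nu=1$. Then $b|t|\le|t|$ if $|t|\ge1$, and $b|t|\le t^2+b^2$ otherwise. We fix the parameters
\[
k=\sqrt{mn}\qquad\text{and}\qquad\eps=\tfrac1{16}\sqrt{k/m}\le\tfrac1{16}.
\]

\begin{defn}
The vector $y$ is \emph{close} for $\tau$ if $\Phi_\tau(y)\le\inf\Phi_\tau+2k$. It is \emph{centered} for $\tau$ if
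\begin{equation}\label{eq:centered}
\Big|\sum_e g_e\nabla_e h\Big|\le\frac18\sum_e\omega\Big(\frac{\nabla_e h}{\sigma_e}\Big)+k\qquad\text{for all }h\in\R^V .
\end{equation}
\end{defn}

We will always have $1/\poly(n)\le\tau\le\poly(n)$. A close vector satisfies $\Phi_\tau(y)\le\Phi_\tau(0)+2k\le\poly(n)$, so its slacks also lie between $1/\poly(n)$ and $\poly(n)$.

\paragraph{Expander Summaries.}
We cannot afford to read all edges after each change of $y$, so we group edges of similar slack into expanders. An unweighted graph $X$ is a \emph{$\phi$-expander} if $|\partial_XS|\ge\phi\min\{\vol_X(S),\vol_X(V(X)\setminus S)\}$ for all $S\subseteq V(X)$. We fix $\phi=\Theta(1/\log^4n)$. A \emph{signed sum at $v$} counts the edges oriented out of $v$ positively and those oriented into $v$ negatively.

\begin{defn}
A \emph{summary} of $(y,\tau)$ is a partition of $E$ into $\phi$-expanders that have $N=\tO(n)$ vertices in total, together with a scale $\sigma_X$ for each expander $X$ and a number $\bar g_e$ for each edge, such that
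\[
\sigma_X\le\sigma_e\le33\sigma_X\quad\text{and}\quad|g_e-\bar g_e|=O(1/\sigma_X)\qquad\text{for all }e\in X .
\]
It gives access to the adjacency lists of every $X$. For a vertex $v$ of $X$, it also returns in $O(\log n)$ time the degree $\deg_X(v)$, a uniformly random edge of $X$ at $v$, and the signed sum of $\bar g_e$ over the edges of $X$ at $v$.
\end{defn}

A summary is cheap to maintain if few slacks change at a time.

\begin{lemma}\label{lem:summary}
Let $(y^0,\tau^0),\dots,(y^J,\tau^J)$ be given online, possibly adaptively, where $J\le\poly(n)$, the $\tau^j$ are nondecreasing, and $y^j$ is close for $\tau^j$. Let $\sigma^j_e$ be the slacks of $(y^j,\tau^j)$, and suppose that $\sum_e\bar\omega(\nabla_e(y^{j+1}-y^j)/\sigma_e^j)\le K$ for all $j<J$. Then a summary of the current pair can be maintained with high probability in $\tO(m+Jn+J\sqrt{mK})$ total time.
\end{lemma}

\paragraph{The Main Lemma.}
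Given a summary, we can make progress toward a centered vector in time that depends on $k$ rather than $m$.

\begin{lemma}\label{lem:recenter}
There is an algorithm $\Recenter(y,\tau)$ that, given a vector $y$ that is close for $\tau$ and a summary of $(y,\tau)$, with high probability runs in $k\cdot n^{o(1)}$ time and returns a vector $y'$ such that
\begin{itemize}
\item $\Phi_\tau(y')\le\Phi_\tau(y)$ and $\sum_e\bar\omega(\nabla_e(y'-y)/\sigma_e)=\tO(k)$, where $\sigma_e$ is the slack at $y$, and
\item either the algorithm correctly reports that $y'$ is centered, or it makes no report and $\Phi_\tau(y')\le\Phi_\tau(y)-k/\polylog(n)$.
\end{itemize}
\end{lemma}

\paragraph{The Flow Algorithm.}
Algorithm~\ref{alg:flow} alternates between recentering and increasing $\tau$. Its last step uses two standard tools.

\begin{theorem}[\cite{Pen16,KP15}]\label{thm:tools}
Each of the following takes $\tO(m)$ time.
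\begin{enumerate}
\item Given vertex demands in an undirected graph with polynomially bounded capacity ratio, route the demands with at most twice the optimal congestion, with high probability.
\item Given a feasible circulation for integer capacities, find an integral one with at least the same profit.
\end{enumerate}
\end{theorem}

\begin{algorithm}[H]
\caption{$\textsc{Circulation}(G,w,c)$}\label{alg:flow}
\begin{enumerate}
\item Set $y\gets0$ and $\tau\gets1/(1+\sum_ew_e|c_e|)$. Maintain a summary of $(y,\tau)$ by Lemma~\ref{lem:summary}.
\item Repeat $y\gets\Recenter(y,\tau)$ until $y$ is reported to be centered.
\item If $\tau\le2m$, set $\tau\gets(1+\eps)\tau$ and go to Step 2.
\item Return the circulation obtained from $y$ by Lemma~\ref{lem:extract}.
\end{enumerate}
\end{algorithm}

The initial vector is close, since $\Phi_\tau\ge0$ and $\Phi_\tau(0)\le1$. Step 2 preserves closeness. The next lemma shows that $y$ is also close after Step 3, so every call to $\Recenter$ is valid.

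\begin{lemma}\label{lem:step}
If $y$ is centered for $\tau$, then $y$ is close for $\tau'=(1+\eps)\tau$.
\end{lemma}
\begin{proof}
Let $z'_e,g'_e,\sigma'_e$ be the values at $(y,\tau')$. Then $\sigma'_e\le\sigma_e$ and
\[
|g'_e-(1+\eps)g_e|=\tau'w_e\,\frac{\eps|z_e|}{(1+|z_e|)(1+|z'_e|)}\le\frac{\eps}{\sigma'_e}.
\]
Fix $h\in\R^V$, and let $\delta_e=|\nabla_eh|/\sigma'_e$ and $W=\sum_e\omega(\delta_e)$. By \eqref{eq:centered}, and by \eqref{eq:young} with $b=\eps$ and $\nu=1/16$,
\[
\Big|\sum_eg'_e\nabla_eh\Big|\le(1+\eps)\Big(\frac W8+k\Big)+\frac W{16}+16\eps^2m\le\frac W4+2k .
\]
At distance $r$ from $\nabla_ey$, the term of $e$ in $\Phi_{\tau'}$ has second derivative at least $(\sigma'_e+r)^{-2}$. Integrating twice, this term exceeds its linear approximation at $y+h$ by at least
\[
\delta_e-\ln(1+\delta_e)\ge\frac{\delta_e^2}{2(1+\delta_e)}\ge\frac{\omega(\delta_e)}4 .
\]
Hence $\Phi_{\tau'}(y+h)\ge\Phi_{\tau'}(y)+\sum_eg'_e\nabla_eh+W/4\ge\Phi_{\tau'}(y)-2k$.
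\end{proof}

\begin{lemma}\label{lem:extract}
If $y$ is centered for $\tau>2m$, then an optimal circulation can be found with high probability in $\tO(m)$ time.
\end{lemma}
\begin{proof}
Apply \eqref{eq:centered} to $t$ times the indicator vector of a set $S$, divide by $t$, and let $t\to\infty$. This shows that $g$, viewed as a flow, has net flow out of $S$ at most $\frac18\sum_{e\in\partial S}1/\sigma_e$ in absolute value. By the maxflow-mincut theorem, the demands routed by $g$ can be routed with congestion $1/8$ under capacities $1/\sigma_e$. So Theorem~\ref{thm:tools} finds a flow $\hat g$ that routes these demands and has $|\hat g_e|\le1/\sigma_e$.

Then $f=(g-\hat g)/\tau$ is a circulation, and it is feasible because $|g_e|+1/\sigma_e=\tau w_e$. Adding $\nabla_ey$ to every $c_e$ does not change the profit of any circulation. In particular, the optimum is at most $\sum_ew_e|c_e+\nabla_ey|$. Since $g_e$ has the sign of $c_e+\nabla_ey$, the profit of $f$ is
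\[
\sum_ef_e(c_e+\nabla_ey)\ge\sum_e\Big(w_e-\frac2{\tau\sigma_e}\Big)|c_e+\nabla_ey|\ge\sum_ew_e|c_e+\nabla_ey|-\frac{2m}\tau .
\]
This falls short of the optimum by less than $1$. The optimum is an integer, so rounding $f$ by Theorem~\ref{thm:tools} gives an optimal circulation.
\end{proof}

It remains to bound the running time.

\begin{lemma}\label{lem:time}
With high probability, Algorithm~\ref{alg:flow} takes $\tO(m)+n^{1+o(1)}$ time.
\end{lemma}
\begin{proof}
There are $O(\eps^{-1}\log n)$ values of $\tau$. For each of them, $\Phi_\tau$ can drop by at most $2k$, so Step 2 makes $\polylog(n)$ calls. Thus Lemma~\ref{lem:summary} applies with $J=\tO(\sqrt{m/k})$ and $K=\tO(k)$, and the summary costs $\tO(m)$ in total. The calls to $\Recenter$ cost $Jk\cdot n^{o(1)}=m^{3/4}n^{1/4}\beta$ for some $\beta=n^{o(1)}$. Finally, $m^{3/4}(n\beta^4)^{1/4}\le m+n\beta^4$.
\end{proof}

Lemmas~\ref{lem:step}--\ref{lem:time} prove Theorem~\ref{thm:flow}, and with it Theorem~\ref{thm:main}.

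\paragraph{Simple Graphs.}
For Theorem~\ref{thm:simple}, we shrink the graph before running an almost-linear time algorithm.

\begin{lemma}\label{lem:sparsify}
There is a deterministic algorithm $\Sparsify(G)$ that, given a simple graph $G=(V,E)$, returns in $O(m)+n^{1.5+o(1)}$ time a weighted graph $G'$ on a superset of $V$, with $O(n)$ vertices and at most $n^{1.5+o(1)}$ edges. For all $s,t\in V$, every $s$-$t$ mincut of $G'$ restricts to an $s$-$t$ mincut of $G$ of the same value.
\end{lemma}

\begin{theorem}[\cite{AKL25}]\label{thm:detGH}
A Gomory-Hu tree of a weighted graph with $m$ edges can be computed deterministically in $m^{1+o(1)}$ time.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Compute a Gomory-Hu tree $T'$ of $G'=\Sparsify(G)$ by Theorem~\ref{thm:detGH}. To remove the extra vertices, scan the edges of $T'$ from heaviest to lightest. Keep an edge if both of its current (possibly contracted) endpoints contain a vertex of $V$, and contract it otherwise. Each node of the resulting tree $T$ contains exactly one vertex of $V$, so we may regard $T$ as a tree on $V$. The total time is $O(m)+n^{1.5+o(1)}$.

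Fix $s,t\in V$, and let $e$ be the last scanned edge of the $s$-$t$ path in $T'$. When $e$ is scanned, each of its endpoints contains $s$ or $t$, or is an endpoint of a path edge that was kept. Hence $e$ is kept. Therefore every lightest edge of the $s$-$t$ path in $T$ is also a lightest edge of the $s$-$t$ path in $T'$. Its cut in $T$ is the restriction to $V$ of its cut in $T'$, which is an $s$-$t$ mincut of $G$ of the right value by Lemma~\ref{lem:sparsify}. So $T$ is a Gomory-Hu tree. One traversal of $T$ from each vertex lists all mincut values in $O(n^2)$ time.
\end{proof}

\section{Recentering with an Expander Summary}\label{sec:recenter}

This section proves Lemma~\ref{lem:recenter}. We fix $\tau$ and write $\Phi=\Phi_\tau$. The symbols $g_e$ and $\sigma_e$ refer to the input vector $y$, and $X$ denotes the expander containing the edge under discussion.

We need three tools. The first says that in an expander, the deviations of the vertices from a median are controlled by the differences across edges. It is a variant of Cheeger's inequality, and we prove it in Appendix~\ref{sec:poincare}.

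\begin{lemma}\label{lem:poincare}
Let $X$ be a $\varphi$-expander with $\varphi\le1$, let $h\in\R^{V(X)}$, and let $\mu$ be a median of $h$ when the vertices are weighted by degree. For both $\beta=\omega$ and $\beta=\bar\omega$,
\[
\sum_v\deg_X(v)\,\beta(h_v-\mu)\le\frac{16}{\varphi^2}\sum_{e\in X}\beta(\nabla_eh).
\]
\end{lemma}

\begin{theorem}[Expander pruning {\cite[Theorem 1.3]{SW19}}]\label{thm:prune}
Given access to the adjacency lists of a $\phi$-expander $X$ and an online sequence of at most $\phi|E(X)|/10$ edge deletions, one can deterministically maintain a growing vertex set $P$ with the following properties. After $j$ deletions, $\vol_X(P)\le8j/\phi$, the undeleted edges with no endpoint in $P$ form a $\phi/6$-expander, and the time spent is $O(j\phi^{-2}\log n)$.
\end{theorem}

\begin{theorem}[Min-ratio cuts {\cite[Theorem 5.4]{BCK24}}; see also~\cite{LW26}]\label{thm:ratio}
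Consider a graph of size at most $\poly(n)$ with edge capacities $\bar u$ between $1/\poly(n)$ and $\poly(n)$, a polynomially bounded vertex vector $\gamma$ that sums to zero, vertex potentials $x$, and a threshold $\eta$. For some $\alpha=n^{o(1)}$, a deterministic data structure supports inserting and deleting edges, moving an amount of $\gamma$ between two vertices, and reading an entry of $x$. For an implicit vertex set $C$, it maintains $\gamma(C)$ and a positive number $U\ge\bar u(\partial C)$ such that
\[
\frac{\gamma(C)}U\le\frac1\alpha\,\min_{S:\,\partial S\ne\emptyset}\frac{\gamma(S)}{\bar u(\partial S)} .
\]
For $0<t\le1/U$, the operation $\textsc{Toggle}(t)$ adds $t$ to $x_v$ for all $v\in C$. It returns a set of edges that includes every edge $i$ for which $\bar u_i\nabla_ix$ has changed by at least $\eta$ since $i$ was inserted or last returned. In total, $j$ toggles return at most $jn^{o(1)}/\eta$ edges. The amortized time is $n^{o(1)}$ per initial edge, operation and returned edge.
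\end{theorem}

We use the parameters
\[
\Gamma=10^7/\phi^2,\qquad\nu=\frac1{24\Gamma},\qquad\theta=\frac\nu{30},\qquad\eta=\frac\kappa{100\alpha},
\]
where $\kappa=1/\polylog(n)$ is at most $\theta$ and is fixed in the proof of Lemma~\ref{lem:certificate}.

\paragraph{The Auxiliary Graph.}
The algorithm keeps a growing set $F\subseteq E$ of \emph{explicit} edges, initially empty. The auxiliary graph $A$ has the vertices $V$ and one \emph{hub} for each expander $X$. Its edges, which we call \emph{links}, are the explicit edges and the \emph{spokes}. There is a spoke $p=(v,X)$ from $v$ to the hub of $X$ as long as the number $d_p$ of edges of $X\setminus F$ at $v$ is positive. Let $b_p$ be the signed sum of $g_e$ over these $d_p$ edges.

We search for a displacement $x\in\R^{V(A)}$, and write $y+x$ for the sum of $y$ and the restriction of $x$ to $V$. For a spoke $p=(v,X)$, and for an edge $e\notin F$ whose endpoints have spokes $p$ and $p'$ to the hub of its expander, define
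\[
a_p(x)=\frac{x_v-x_X}{\sigma_X},\qquad q_e(x)=a_p(x)^2+a_{p'}(x)^2,\qquad
Q(x)=\sum_{e\notin F}q_e(x)=\sum_pd_p\,a_p(x)^2 .
\]
Let $\Delta_e(x)$ be the change in $\psi(z_e)$ when $y$ is replaced by $y+x$. In place of $\Phi(y+x)-\Phi(y)$, we decrease the function
\begin{align*}
M(x)&=\sum_{e\in F}\Delta_e(x)+\sum_{e\notin F}\big(g_e\nabla_ex+5q_e(x)\big)\\
&=\sum_{e\in F}\Delta_e(x)+\sum_p\big(b_p\nabla_px+5d_p\,a_p(x)^2\big).
\end{align*}
By the second line, $M(x)=\sum_iM_i(\nabla_ix)$ with one convex function $M_i$ for each link $i$. We give the links the capacities
\[
u_e=\frac1{\text{slack of $e$ at $y+x$}}\quad(e\in F),\qquad\qquad u_p=\frac{\sqrt{d_p}+\eps d_p}{\sigma_X}.
\]

\begin{prop}\label{prop:smooth}
Let $\bar u_i$ be the capacity of a link $i$ at some point. As long as $\nabla_ix$ stays within $1/(2\bar u_i)$ of its value at that point and $M_i$ is unchanged, we have $\bar u_i/2\le u_i\le2\bar u_i$ and $M_i''\le10\bar u_i^2$.
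\end{prop}
\begin{proof}
For an explicit edge, $1/u_i$ is $1$-Lipschitz and $M_i''=u_i^2$. For a spoke, $u_p$ is constant and $M_p''=10d_p/\sigma_X^2$.
\end{proof}

\paragraph{Estimating the Gradient.}
Computing all $b_p$ would take $\Omega(m)$ time. We estimate them instead, using the stored values $\bar g_e$ to reduce the variance, as in~\cite{JZ13}.

\begin{prop}\label{prop:sample}
With high probability, we can maintain estimates $\tilde b_p$ with $|\tilde b_p-b_p|\le\eta u_p$ in $k\cdot n^{o(1)}+\tO(|F|)$ total time.
\end{prop}
\begin{proof}
The summary gives the signed sum of $\bar g_e$ for each spoke, and the differences $g_e-\bar g_e$ are $O(1/\sigma_X)$. By Hoeffding's inequality, $O((\eta\eps)^{-2}\log n)$ fresh random edges per spoke give initial estimates with error at most $\eta\eps d_p/(2\sigma_X)$. This takes $N\eps^{-2}n^{o(1)}=k\cdot n^{o(1)}$ time. When an edge becomes explicit, we subtract its exact contribution at both endpoints, which leaves the errors unchanged. So the error is at most $\eta u_p$ until $d_p$ falls below half of its initial value. At that moment we compute $b_p$ exactly, and charge the scan to the explicit edges of $X$ at $v$.
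\end{proof}

\paragraph{The Algorithm.}
We run the data structure of Theorem~\ref{thm:ratio} on $A$. Each link $i$ has a stored capacity $\bar u_i$ and a stored derivative $\bar\gamma_i$, and the entry of $\gamma$ at a vertex is the signed sum of the $\bar\gamma_i$ there. We use two operations.

To \emph{refresh} a link $i$, read $x$ at its endpoints and reinsert it with $\bar u_i=u_i$. Set $\bar\gamma_i$ to $M_i'(\nabla_ix)$, computed with $\tilde b_p$ in place of $b_p$.

To \emph{open} a spoke $p=(v,X)$, repeat the following until $d_p=0$. Take an edge of $X\setminus F$ at $v$, which we call a \emph{forced} edge, and delete it from $X$ using Theorem~\ref{thm:prune}. Add to $F$ this edge and all edges of $X$ at newly pruned vertices. If the deletion would exceed the limit of Theorem~\ref{thm:prune}, add all of $X$ to $F$ instead. Afterwards, remove the spokes of degree zero and refresh all new or changed links.

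Thus every $X\setminus F$ is always a $\phi/6$-expander (possibly empty), and $|F|$ is at most $10/\phi$ times the number of forced edges. The deletions are undone at the end of the call, so the summary is not affected.

\begin{algorithm}[H]
\caption{$\Recenter(y,\tau)$}\label{alg:recenter}
\begin{enumerate}
\item Set $F\gets\emptyset$ and $x\gets0$. Compute the estimates $\tilde b_p$ and refresh all spokes.
\item While $\gamma(C)/U\le-\kappa/\alpha$:
\begin{enumerate}
\item Call $\textsc{Toggle}(\eta/U)$ and refresh the returned links.
\item While a remaining spoke $p$ that was refreshed in this iteration has $|a_p(x)|\ge\theta$, open it.
\end{enumerate}
\item Return $y'=y+x$. If $Q(x)\le\nu k/464$, report that $y'$ is centered.
\end{enumerate}
\end{algorithm}

In the analysis, we assume that the estimates of Proposition~\ref{prop:sample} are accurate.

\begin{prop}\label{prop:invariant}
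Whenever the loop condition is tested, $|\bar\gamma_i-M_i'(\nabla_ix)|\le11\eta\bar u_i$ for every link $i$. At all times, $|a_p(x)|\le2\theta$ for every spoke $p$.
\end{prop}
\begin{proof}
When the condition is tested, $\bar u_i\nabla_ix$ has changed by less than $\eta$ since $i$ was last refreshed, and $M_i$ has not changed. By Proposition~\ref{prop:smooth}, the derivative has moved by at most $10\eta\bar u_i$. The estimate $\tilde b_p$ adds an error of at most $\eta\bar u_i$.

A toggle changes $\bar u_i\nabla_ix$ by at most $\eta$, so the change since the last refresh never exceeds $2\eta$. A spoke that survives an iteration had $|a_p|<\theta$ at its last refresh. Since $\bar u_p\ge1/\sigma_X$, we get $|a_p(x)|\le\theta+2\eta\le2\theta$.
\end{proof}

For $e\notin F$, let $\delta_e=|\nabla_ex|/\sigma_e$. Since $\sigma_e\ge\sigma_X$, we have
\begin{equation}\label{eq:delta}
\delta_e\le4\theta\le\tfrac12\qquad\text{and}\qquad\delta_e^2\le2q_e(x).
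\end{equation}
So the slack of $e$ stays in $[\sigma_e/2,\,3\sigma_e/2]$ on the segment from $y$ to $y+x$, and the second derivative of its term is at most $4/\sigma_e^2$ there. This gives
\begin{equation}\label{eq:upper}
\Delta_e(x)\le g_e\nabla_ex+2\delta_e^2\le g_e\nabla_ex+4q_e(x).
\end{equation}
In other words, $M$ overcharges every edge $e\notin F$ by at least $q_e(x)$. This surplus pays for opening spokes.

\begin{lemma}\label{lem:descent}
Algorithm~\ref{alg:recenter} takes $k\cdot n^{o(1)}$ time. At its end, $|F|\le20k/(\phi\theta^2)$, $Q(x)\le2k$ and $\Phi(y')\le\Phi(y)-Q(x)$.
\end{lemma}
\begin{proof}
Since $y$ is close, \eqref{eq:upper} shows that at all times
\begin{equation}\label{eq:sandwich}
-2k\le\Phi(y+x)-\Phi(y)\le M(x)-Q(x).
\end{equation}
Initially $M=0$. By \eqref{eq:upper}, making an edge $e$ explicit lowers $M$ by at least $q_e(x)\ge0$, and $q_e(x)\ge\theta^2$ if $e$ is forced. Now consider a toggle, and let $t_i$ be the change in $\nabla_ix$. We have $\sum_i\bar u_i|t_i|\le\eta$ and $\sum_i\bar\gamma_it_i=\eta\gamma(C)/U\le-100\eta^2$. By Propositions~\ref{prop:smooth} and~\ref{prop:invariant}, $M$ changes by at most
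\[
\sum_i\big(\bar\gamma_it_i+11\eta\bar u_i|t_i|+5\bar u_i^2t_i^2\big)\le-84\eta^2 .
\]
So $M$ never increases, and by \eqref{eq:sandwich} it never falls below $-2k$. Hence there are at most $k/\eta^2$ toggles and at most $2k/\theta^2$ forced edges. This bounds $|F|$, and the other two inequalities follow from \eqref{eq:sandwich} and $M\le0$.

The vector $y+x$ is close throughout, so all capacities and derivatives are in the range that Theorem~\ref{thm:ratio} requires. There are $N$ initial refreshes, at most $kn^{o(1)}/\eta^3$ refreshes of returned links, and $O(|F|)$ refreshes caused by opening spokes. Pruning and listing the new explicit edges take $\tO(k)$ time. Since $1/\eta=n^{o(1)}$ and $n\le k$, the total time is $k\cdot n^{o(1)}$.
\end{proof}

\begin{lemma}\label{lem:certificate}
If $Q(x)\le\nu k/464$ at the end of Algorithm~\ref{alg:recenter}, then $y'$ is centered.
\end{lemma}
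\begin{proof}
Since the loop has stopped, every $S\subseteq V(A)$ has $\gamma(S)\ge-\kappa\bar u(\partial S)$. Passing to complements gives $|\gamma(S)|\le\kappa\bar u(\partial S)$. Integrating over the level sets of a vector $h\in\R^{V(A)}$, we get $|\sum_i\bar\gamma_i\nabla_ih|\le\kappa\sum_i\bar u_i|\nabla_ih|$. By Propositions~\ref{prop:smooth} and~\ref{prop:invariant},
\begin{equation}\label{eq:stationary}
\Big|\sum_iM_i'(\nabla_ix)\,\nabla_ih\Big|\le4\kappa\sum_iu_i|\nabla_ih| .
\end{equation}

Let $g'_e$ and $\sigma'_e$ be the values at $y'$. Fix $h\in\R^V$ and let $W=\sum_e\omega(\nabla_eh/\sigma'_e)$. Extend $h$ to each hub $X$ by a degree-weighted median of $h$ on the $\phi/6$-expander $X\setminus F$. Every $e\notin F$ has $\sigma'_e\le\frac32\sigma_e\le50\sigma_X$. Together with Lemma~\ref{lem:poincare} applied to $h/\sigma_X$, this shows that each of the three sums
\begin{equation}\label{eq:three}
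\sum_{e\in F}\omega\Big(\frac{\nabla_eh}{\sigma'_e}\Big),\qquad
\sum_{e\notin F}\omega\Big(\frac{\nabla_eh}{\sigma_X}\Big),\qquad
\sum_pd_p\,\omega(a_p(h))
\end{equation}
is at most $16\,(6/\phi)^2\cdot50^2\,W\le\Gamma W$.

By the definition of $M$, the sum on the left of \eqref{eq:stationary} equals
\[
\sum_{e\in F}g'_e\nabla_eh+\sum_{e\notin F}g_e\nabla_eh+\sum_p10\,d_p\,a_p(x)\,a_p(h).
\]
For $e\notin F$, the bound on the second derivative gives $|g'_e-g_e|\le4\delta_e/\sigma_e\le4\delta_e/\sigma_X$. Therefore
\[
\Big|\sum_eg'_e\nabla_eh\Big|\le\sum_{e\in F}4\kappa\frac{|\nabla_eh|}{\sigma'_e}+\sum_{e\notin F}4\delta_e\frac{|\nabla_eh|}{\sigma_X}+\sum_pd_p\,\xi_p\,|a_p(h)|,
\]
where $\xi_p=4\kappa(d_p^{-1/2}+\eps)+10|a_p(x)|$. The coefficients $4\kappa$, $4\delta_e$ and $\xi_p$ are all at most $28\theta\le\nu$. We apply \eqref{eq:young} to every term, and use \eqref{eq:delta}, \eqref{eq:three} and the bound $d_p\xi_p^2\le64\kappa^2(1+\eps^2d_p)+200\,d_p\,a_p(x)^2$. The result is
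\[
\Big|\sum_eg'_e\nabla_eh\Big|\le3\nu\Gamma W+\frac{\kappa^2\big(16|F|+64N+128\eps^2m\big)}\nu+\frac{232\,Q(x)}\nu .
\]
The first term is $W/8$, and the last is at most $k/2$. Each of $|F|$, $N$ and $\eps^2m$ is $\tO(k)$, with a bound that does not depend on $\kappa$. So we can fix $\kappa=1/\polylog(n)$ such that the middle term is at most $k/2$. This proves \eqref{eq:centered} for $y'$.
\end{proof}

\paragraph{Proof of Lemma~\ref{lem:recenter}.}
Lemma~\ref{lem:descent} gives the running time and $\Phi(y')\le\Phi(y)$. By \eqref{eq:delta}, we have $\sum_e\bar\omega(\nabla_ex/\sigma_e)\le|F|+2Q(x)=\tO(k)$. A report that $y'$ is centered is correct by Lemma~\ref{lem:certificate}. If there is no report, then $\Phi$ has dropped by at least $Q(x)>\nu k/464$. \qed

\section{Maintaining an Expander Summary}\label{sec:summary}

We now prove Lemma~\ref{lem:summary}, following the approach of~\cite{BLN20,BLL21}. The difference is that one of our steps may change a slack by an arbitrarily large factor. For this reason we measure changes by the truncated square $\bar\omega$.

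\begin{theorem}[{\cite[Theorem 4.3]{BBG22}}]\label{thm:dynexp}
For some $\phi=\Theta(1/\log^4n)$, one can maintain a partition of the edges of an unweighted $n$-vertex graph into $\phi$-expanders with $\tO(n)$ vertices in total, under edge insertions and deletions. The algorithm lists all changes to the partition and succeeds with high probability against an adaptive adversary. It takes near-linear preprocessing time and $\polylog(n)$ amortized time per update.
\end{theorem}

We rebuild the summary from scratch whenever $\tau$ exceeds twice its value at the last rebuild. This happens $O(\log n)$ times, so we may assume that $\tau^j\in[\tau^0,2\tau^0]$ for all $j$. Let $\zeta_e^j$ and $s_e^j$ be the values of $z_e$ and $\sigma_e$ at $(y^j,\tau^0)$. Then $\sigma_e^j\le s_e^j\le2\sigma_e^j$. Define
\[
\lambda_e^j=\sgn(\zeta_e^j)\ln(1+|\zeta_e^j|)\qquad\text{and}\qquad
\dist(j,j')=\Big(\sum_e\bar\omega(\lambda_e^j-\lambda_e^{j'})\Big)^{1/2}.
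\]
As a function of $\nabla_ey$, the quantity $\lambda_e$ has derivative $1/s_e$, and $s_e$ is $1$-Lipschitz. So for $\delta=|\nabla_e(y^j-y^{j'})|/s_e^j$ we have
\begin{equation}\label{eq:lambda}
|\lambda_e^j-\lambda_e^{j'}|\ge\ln(1+\delta),\qquad\text{and}\qquad|\lambda_e^j-\lambda_e^{j'}|\le2\delta\ \text{ if }\delta\le\tfrac12 .
\end{equation}
In particular, $\bar\omega(\delta)$ and $\bar\omega(\lambda_e^j-\lambda_e^{j'})$ are within a factor $4$ of each other. The hypothesis of the lemma thus gives $\dist(j,j+1)\le2\sqrt K$. Since $\dist$ satisfies the triangle inequality and is at most $\sqrt m$,
\begin{equation}\label{eq:dist}
\dist(j,j')^2\le2|j-j'|\sqrt{mK}.
\end{equation}

\paragraph{The Data Structure.}
Each edge $e$ has a \emph{reference time} $r=r(e)$, initially $0$. Its scale is the power of two in $(s_e^r/12,\,s_e^r/6]$. There are $O(\log n)$ scales, and we apply Theorem~\ref{thm:dynexp} to the edges of each. At time $j$ we use $\bar g_e=\tau^jw_e\psi'(\zeta_e^r)$. We store these values without the common factor $\tau^j$, and keep the adjacency lists in balanced search trees. This supports all queries to the summary, and changing one reference time takes $\polylog(n)$ amortized time.

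We say that the structure is \emph{valid at $j$} if $|\lambda_e^j-\lambda_e^{r(e)}|\le1$ for all $e$.

\begin{prop}\label{prop:valid}
If the structure is valid at $j$, then it is a summary of $(y^j,\tau^j)$, and $\sigma_X\le s_e^j\le33\sigma_X$ for all $e\in X$.
\end{prop}
\begin{proof}
Since $|\lambda_e|=\ln(\tau^0w_es_e)$, the numbers $s_e^j$ and $s_e^r$ are within a factor $\exp(1)<2.75$ of each other. As $6\sigma_X\le s_e^r<12\sigma_X$, we get $\sigma_X\le s_e^j/2\le\sigma_e^j\le s_e^j\le33\sigma_X$.

Let $z$ be the value of $z_e$ at $(y^j,\tau^j)$. Over the interval between $\zeta_e^r$ and $z$, the integral of $1/(1+|\zeta|)$ is at most $1+\ln2$. Hence $1+|\zeta|=\Theta(1+|z|)$ on this interval, and the integral of $\psi''$ over it is $O(1/(1+|z|))$. Multiplying by $\tau^jw_e$ gives $|g_e-\bar g_e|=O(1/\sigma_e^j)=O(1/\sigma_X)$.
\end{proof}

Let $\Lambda=\lfloor\log_2J\rfloor+1$. When $y^j$ arrives, we make one \emph{pass} for each $i=0,1,\dots$ such that $2^i$ divides $j$. In pass $i$, let $h=y^j-y^{j-2^i}$. For each current expander $X$, compute a degree-weighted median $\mu_X$ of $h$, and collect all edges of $X$ at vertices $v$ with $|h_v-\mu_X|>\sigma_X/(12\Lambda)$. Then set $r(e)\gets j$ for all collected edges.

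\begin{lemma}
After the passes for $j$, every edge has $|\lambda_e^j-\lambda_e^{r(e)}|\le2/3$. All passes together take $\tO(Jn+J\sqrt{mK})$ time.
\end{lemma}
\begin{proof}
Suppose that at the start of pass $i$ the structure is valid at $j$ or at $j-2^i$. An edge that is not collected has $|\nabla_eh|\le\sigma_X/(6\Lambda)$. By Proposition~\ref{prop:valid} and \eqref{eq:lambda}, it satisfies
\begin{equation}\label{eq:quiet}
|\lambda_e^j-\lambda_e^{j-2^i}|\le\frac1{3\Lambda}.
\end{equation}

We prove the first claim by induction on $j$. At the start of pass $0$, the structure is valid at $j-1$. By the induction hypothesis and \eqref{eq:quiet}, it is valid at $j$ after this pass, and it stays so. Hence \eqref{eq:quiet} applies in every pass. The interval $[r(e),j]$ splits into at most $2\Lambda$ intervals $[j'-2^i,j']$ in which $2^i$ divides $j'$. Since $j'>r(e)$, the edge $e$ was not collected in any of the corresponding passes. Summing \eqref{eq:quiet} over these intervals proves the claim.

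By Lemma~\ref{lem:poincare}, the number of edges collected in pass $i$ is at most
\[
(12\Lambda)^2\sum_X\sum_v\deg_X(v)\,\bar\omega\Big(\frac{h_v-\mu_X}{\sigma_X}\Big)
\le\polylog(n)\sum_X\sum_{e\in X}\bar\omega\Big(\frac{\nabla_eh}{\sigma_X}\Big).
\]
By Proposition~\ref{prop:valid} and \eqref{eq:lambda}, this is $\tO(\dist(j-2^i,j)^2)$, which is $\tO(2^i\sqrt{mK})$ by \eqref{eq:dist}. The medians take $\tO(n)$ time per pass. There are at most $J/2^i$ passes with index $i$, and summing over $i$ gives the time bound.
\end{proof}

Adding $\tO(m)$ time for the rebuilds completes the proof of Lemma~\ref{lem:summary}.

\section{Sparsifying a Simple Graph}\label{sec:simple}

In this section $G$ is simple, and we prove Lemma~\ref{lem:sparsify}. Let $V_{\ge D}$ be the set of vertices of degree at least $D$. We first partition $V_{\ge D}$ into a few groups that every small cut nearly respects. The construction follows the well-linked partitioning of~\cite{LPS21}. To absorb the overhead of expander decomposition, we run it on only a small fraction of each adjacency list.

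\begin{theorem}[\cite{CGL20}]\label{thm:exp}
There are $\rho=n^{o(1)}$ and a deterministic algorithm that, given an unweighted graph $H$ with $n$ vertices and $m'\le n^2$ edges, partitions the vertices in $O((m'+n)\rho)$ time so that every part induces a $1/\rho$-expander and at most $m'/8$ edges join different parts.
\end{theorem}

\begin{lemma}\label{lem:groups}
There are $R=n^{o(1)}$ and a deterministic algorithm that, given $D\ge1$, partitions $V_{\ge D}$ into at most $Rn/D$ groups in $O(m)+n^{1+o(1)}$ time. For every $S\subseteq V$, some union of groups $\hat S$ satisfies
\[
\vol\big(\hat S\,\triangle\,(S\cap V_{\ge D})\big)\le R\,|\partial S| .
\]
\end{lemma}
\begin{proof}
Let $d(v)=\lceil\deg(v)/\rho\rceil$ and $d(Y)=\sum_{v\in Y}d(v)$. Start with $Y=V_{\ge D}$, and repeat the following round until $Y$ is empty. Every $v\in Y$ picks the first $d(v)$ edges of its adjacency list. Apply Theorem~\ref{thm:exp} to the graph $H$ of picked edges. Call $v\in Y$ \emph{settled} if at least half of the edges it picked lie inside its part. The settled vertices of each part form a group and are removed from $Y$.

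At most $d(Y)/8$ edges join different parts, and each was picked at most twice. So the values $d(v)/2$ of the unsettled vertices sum to at most $d(Y)/4$, and $d(Y)$ at least halves in every round. Hence there are at most $L=2\log_2n+1$ rounds. Initially $d(Y)\le2m/\rho+n$, so the total time is $O(m+Ln\rho)$.

A settled vertex $v$ in a part $P$ has degree at least $\deg(v)/(2\rho)$ in $H[P]$. Because $G$ is simple, this implies $|P|\ge D/(2\rho)$. So each round creates at most $2\rho n/D$ groups.

Now fix $S$. Put the group of a part $P$ into $\hat S$ if $P\cap S$ has more volume in $H[P]$ than $P\setminus S$. The vertices of this group on which $S$ and $\hat S$ disagree lie on the side of smaller volume. By expansion, their degrees in $G$ sum to at most $2\rho\cdot\rho\,|\partial S\cap E(H[P])|$. The parts of one round are disjoint, so the lemma holds with $R=2\rho^2L$.
\end{proof}

We apply Lemma~\ref{lem:groups} with $D=\sqrt{10Rn}=n^{0.5+o(1)}$. This gives at most $D/10$ groups. There may still be many edges between the groups, so we merge groups before applying the star transform of~\cite{KK26}. Step 3 below is the shaving step of Kawarabayashi and Thorup~\cite{KT19}.

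\begin{algorithm}[H]
\caption{$\Sparsify(G)$}\label{alg:sparsify}
\begin{enumerate}
\item Compute the groups. Form a weighted graph $G^*$ from $G[V_{\ge D}]$ by contracting each group.
\item Compute a Gomory-Hu tree of $G^*$, and delete its edges of weight at most $(R+1)n$. The union of the groups in each remaining component is a \emph{cluster}.
\item Let the \emph{core} of a cluster be the set of its vertices that have at least $9/10$ of their neighbors in the cluster.
\item For each core that spans an edge, add a new hub vertex $o$, and replace every edge $vv'$ inside the core by the two edges $vo$ and $ov'$. Merge parallel edges into weighted edges, and return the resulting graph $G'$.
\end{enumerate}
\end{algorithm}

\begin{prop}\label{prop:size}
Algorithm~\ref{alg:sparsify} takes $O(m)+n^{1+o(1)}$ time, and $G'$ has $O(n)$ vertices and at most $n^{1.5+o(1)}$ edges.
\end{prop}
\begin{proof}
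One scan of $E$ fills the adjacency matrix of $G^*$, which has at most $D^2=n^{1+o(1)}$ entries. Step 2 takes $n^{1+o(1)}$ time by Theorem~\ref{thm:detGH}. Steps 3 and 4 need only one scan of $E$ each, with a counter at every vertex.

Let $B$ be the set of edges of $G$ that do not lie inside a cluster. At most $nD$ of them have an endpoint outside $V_{\ge D}$. Each of the others crosses the cut of one of the at most $D/10$ deleted tree edges. Hence $|B|\le nD+(R+1)nD/10=n^{1.5+o(1)}$. A vertex of $V_{\ge D}$ outside the cores has at least a tenth of its edges in $B$, so these vertices have total degree at most $20|B|$. Thus $G'$ has at most $21|B|$ original edges, and at most $n$ edges at hubs.
\end{proof}

\begin{prop}\label{prop:cuts}
For $s,t\in V$, every $s$-$t$ mincut of $G'$ restricts to an $s$-$t$ mincut of $G$ of the same value.
\end{prop}
\begin{proof}
We obtained $G'$ by replacing edges with paths, so every cut of $G'$ weighs at least as much as its restriction to $G$. It is therefore enough to extend an $s$-$t$ mincut $S$ of $G$ to a cut of $G'$ of the same value.

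Since $G$ is simple, $|\partial S|\le\deg(s)<n$. Let $\hat S$ be given by Lemma~\ref{lem:groups}, and let $Z=\hat S\,\triangle\,(S\cap V_{\ge D})$. Then $\vol(Z)\le Rn$, and so $|Z|\le Rn/D=D/10$. The cut $\hat S$ has weight at most $|\partial S|+\vol(Z)\le(R+1)n$ in $G^*$. No cut of this weight separates two groups of the same cluster, so $\hat S$ is a union of clusters. Add a hub to $S$ exactly when its cluster is contained in $\hat S$. A vertex of a cluster is then separated from the hub if and only if it is in $Z$.

Consider a core vertex $v\in Z$. It has at least $0.9\deg(v)-D/10\ge0.8\deg(v)$ neighbors that are in its cluster and not in $Z$. All of them are across the cut $S$ from $v$. Moving $v$ to the other side would make the cut smaller, so $v\in\{s,t\}$. The vertices of $Z$ in one cluster all lie on the same side of $S$, while $s$ and $t$ do not. Hence each core has at most one vertex that is separated from its hub. So a replacement path $v,o,v'$ is cut once if $vv'\in\partial S$, and is not cut otherwise. The extended cut therefore has value $|\partial S|$.
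\end{proof}

Propositions~\ref{prop:size} and~\ref{prop:cuts} prove Lemma~\ref{lem:sparsify}.

\section{Conclusion}

We showed that a Gomory-Hu tree can be built in near-linear time in weighted graphs with at least $n^{1+\delta}$ edges, and in deterministic linear time in simple graphs with at least $n^{1.5+\delta}$ edges. The main case left open is that of sparse graphs. Our recentering step reduces the number of edges given to the min-ratio data structure, but it keeps all the vertices. A similar reduction in the number of vertices would be a natural route to an $\tO(m)$-time algorithm at every density.

It also remains open whether $O(n^2)$ time is possible in weighted graphs. The sparsifier of Section~\ref{sec:simple} depends on every mincut having fewer than $n$ edges, while the flow algorithm loses several logarithmic factors in maintaining its expanders.

\appendix

\section{Proof of Lemma~\ref{lem:poincare}}\label{sec:poincare}

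Shift $h$ so that $\mu=0$. Let $\pi_v=\sgn(h_v)\beta(h_v)$ and $\Sigma=\sum_v\deg_X(v)\beta(h_v)$. For $r>0$, each of the sets $\{v:\pi_v>r\}$ and $\{v:\pi_v<-r\}$ has at most half of the volume of $X$. Applying expansion to these sets and integrating over $r$ gives
\[
\varphi\,\Sigma\le\sum_{e\in X}|\nabla_e\pi| .
\]

Fix an edge $e=(v,v')$, and let $B=\min\{1,\max\{|h_v|,|h_{v'}|\}\}$, so that $B^2\le\beta(h_v)+\beta(h_{v'})$. Let $t=|\nabla_eh|$ if $\beta=\omega$, and $t=\min\{1,|\nabla_eh|\}$ if $\beta=\bar\omega$. In both cases $\omega(t)=\beta(\nabla_eh)$.

Between $h_v$ and $h_{v'}$, the function $r\mapsto\sgn(r)\beta(r)$ has slope at most $2B$. If $\beta=\bar\omega$, its absolute value there is also at most $B$. So $|\nabla_e\pi|\le2Bt$ in both cases. By \eqref{eq:young} with $b=\varphi B/4$ and $\nu=1$,
\[
|\nabla_e\pi|\le\frac8\varphi\cdot\frac{\varphi B}4\,t\le\frac8\varphi\,\beta(\nabla_eh)+\frac\varphi2\big(\beta(h_v)+\beta(h_{v'})\big).
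\]
Summing over the edges gives $\varphi\Sigma\le\frac8\varphi\sum_{e\in X}\beta(\nabla_eh)+\frac\varphi2\Sigma$, and the lemma follows. \qed

\end{document}
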